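\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{sublem}[thm]{Sublemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\GL}{\mathrm{GL}^+(2,\bR)}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\dv}{div}

\title[Totally geodesic submanifolds]{Totally geodesic submanifolds of
Teichm\"uller space of dimension at least three}
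\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every totally geodesic complex submanifold of Teichm\"uller
space of dimension at least three is a covering construction. The
exceptional totally geodesic surfaces of Eskin, McMullen, Mukamel and
Wright therefore have no analogues in higher dimension. As an application,
a complete hyperbolic complex manifold of dimension at least three that
embeds holomorphically and isometrically in a Teichm\"uller space is itself
a Teichm\"uller space.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Exceptional totally geodesic submanifolds}
Any two distinct points of the Teichm\"uller space $\cT_{g,n}$ lie on a
unique Teichm\"uller disk. A closed connected complex submanifold
$N\subset\cT_{g,n}$ is \emph{totally geodesic} if it contains the disk
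through any two of its points. All dimensions in this paper are complex
unless stated otherwise.

The classical examples of dimension greater than one come from pulling back
complex structures along a branched cover. McMullen, Mukamel and Wright
\cite{MMW} found the first example of a different kind, a surface in
$\cT_{1,3}$. Together with Eskin they found two more, in $\cT_{1,4}$ and
$\cT_{2,1}$ \cite{EMMW}. These discoveries raised the question of whether
there are exceptional examples of dimension three or more. We show that
there are none.

\subsection{Main result}
Let $X\in\cT_{g,n}$, viewed as a closed Riemann surface with $n$ marked
points. Let $Z$ be a closed Riemann surface and $P\subset Z$ a finite set
with $\dim \cT(Z,P)>0$. Call a branched cover $\pi:X\to Z$
\emph{admissible} if
\begin{itemize}
\item every ramification point and every marked point maps into $P$, and
\item every point of $\pi^{-1}(P)$ is ramified or marked.
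\end{itemize}
We allow $\pi$ to have degree one. Pulling back complex structures gives a
map $\cT(Z,P)\to\cT_{g,n}$, whose image we call a \emph{covering
construction}.

\begin{thm}\label{T:main}
Every totally geodesic submanifold of $\cT_{g,n}$ of dimension at least
three is a covering construction.
\end{thm}

The examples above show that the bound on the dimension is sharp. Theorem
\ref{T:main2} gives a more precise statement, which identifies the cover.
We do not classify totally geodesic surfaces; see Section \ref{SS:Open}.

Wright \cite{Wr} proved that totally geodesic submanifolds of dimension at
least two cover algebraic subvarieties of $\cM_{g,n}$, and that each moduli
space contains only finitely many of these. Benirschke and Serv\'an
\cite{BS} proved the conclusion of Theorem \ref{T:main}, in dimension at
least two, under the hypothesis that $N$ is an isometrically embedded
Teichm\"uller space. The work closest to ours is that of Benirschke
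\cite{B}. He attached a linear system to a general point of $N$, and used
it to bound the dimension of $N$ and to classify the case of at most two
zeros. The boundary and the large scale structure of $N$ are studied in
\cite{BDR,AHW}.

Our strategy has a parallel in the work of Apisa and Wright on generalizations of
the Eierlegende-Wollmilchsau \cite{AW}. They study an orbit closure through
a canonical map to a smaller surface. In their exceptional examples, the
local monodromy of the cover is tied to the orders of the singularities of
the base, and Gauss--Bonnet on the base then controls the cover. We use
a similar relation between orders and monodromy as an obstruction. We do not use
their classification theorem or their degeneration arguments.

Our canonical map $\pi:X\to Z$ is the one defined by Benirschke's linear
system. The quadratic differentials tangent to $N$ need not descend to $Z$.
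Their square roots do descend, as one-forms with values in a local system
$\bV$ with finite monodromy, and the goal is to prove that $\bV$ has rank
one. The main new step is that \emph{every} holomorphic $\bV$-valued
one-form comes from $N$. This bounds the total local monodromy of $\bV$
from above. Gauss--Bonnet bounds it from below. When $\bV$ has rank at
least two, the two bounds force $\dim N\le 2$.

The main step uses a variant of Rudin's equimeasurability theorem
\cite{Ru}, a tool brought to Teichm\"uller theory by Markovic \cite{Ma} and
used in \cite{EM,BS}. It is also analogous to Douglas's description of
contractive projections on $L^1$ \cite{Do}. Local systems of rank two with
dihedral monodromy underlie the examples in \cite{EMMW}.

\subsection{Main applications}
The quadratic differentials whose disks lie in a $d$-dimensional totally
geodesic submanifold, $d\geq 2$, give a $\GL$-invariant subvariety of rank
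$d$ \cite{Wr}. Mirzakhani conjectured that invariant subvarieties of higher
rank are components of strata or loci of covers. This fails in rank two
\cite{MMW,EMMW}, and it holds when the rank is large compared to the genus
\cite{AW2}. Theorem \ref{T:main} proves it in every rank $d\ge3$, and in
every genus, for the invariant subvarieties that come from totally geodesic
submanifolds.

The theorem also has a purely complex analytic consequence. Recall that the
Teichm\"uller metric is the Kobayashi metric of $\cT_{g,n}$.

\begin{cor}\label{C:Isometry}
Let $M$ be a connected, complete Kobayashi hyperbolic complex manifold of
dimension at least three. If there is a holomorphic map $M\to\cT_{g,n}$
preserving Kobayashi distance, then $M$ is biholomorphic to a
Teichm\"uller space and its image is a covering construction.
\end{cor}

Such maps were previously understood when $M$ is a bounded symmetric domain
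\cite{An} or a Teichm\"uller space \cite{BS}.

\section{Covering constructions}

In this section we fix notation and recall why covering constructions are
totally geodesic.

Let $Q(X)$ be the space of meromorphic quadratic differentials on $X$ whose
poles are simple and lie at marked points, with the norm
$\|q\|=\int_X|q|$. Define $Q(Z,P)$ in the same way. The space $Q(X)$ is the
cotangent space to $\cT_{g,n}$ at $X$. A nonzero $q\in Q(X)$ generates a
Teichm\"uller disk, given by the Beltrami coefficients $t|q|/q$ with
$|t|<1$. This disk is the projection of the $\GL$-orbit of $(X,q)$. Its
tangent vector at $X$ is the unit vector $v_q\in Q(X)^*$ defined by
\[
v_q(\phi)=\int_X\phi\,\frac{|q|}{q}.
\]
For nonzero $\phi$, we have $v_q(\phi)=\|\phi\|$ exactly when $\phi$ is a
positive multiple of $q$.

\begin{lem}\label{L:Cover}
If $\pi:X\to Z$ is admissible, then $\cT(Z,P)\to\cT_{g,n}$ is a holomorphic
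isometric embedding. Its image is totally geodesic, and is the union of the
disks generated by the nonzero elements of $\pi^*Q(Z,P)$.
\end{lem}

\begin{proof}
The first condition in the definition of admissible makes the map well
defined and holomorphic. A simple pole does not pull back to a pole at a
ramification point, so the second condition gives
$\pi^*Q(Z,P)\subset Q(X)$. The same inclusion holds at every point of
$\cT(Z,P)$. Hence each Teichm\"uller disk maps isometrically onto a
Teichm\"uller disk. All the claims follow, since any two points of
$\cT(Z,P)$ lie on a disk.
\end{proof}

\begin{ex}
A cyclic cover of the sphere is admissible if $P$ is its set of branch
values and $|P|\geq 4$. Hyperelliptic loci arise this way, as do the
families of Riemann surfaces underlying the generalized
Eierlegende-Wollmilchsaus of \cite{AW}.
\end{ex}

\section{Preliminaries on totally geodesic submanifolds}

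From now on $N\subset\cT_{g,n}$ is totally geodesic of dimension $d\ge2$.
The results of this section are essentially known; compare
\cite{Wr,B,AHW}. We derive them in the form that we need.

\subsection{The cotangent bundle}
For $X\in N$, let $Q_XN\subset Q(X)$ consist of $0$ and the differentials
whose disks lie in $N$. The union $QN$ of these sets is closed and
$\GL$-invariant.

\begin{lem}\label{L:Restriction}
Restriction of covectors is a homeomorphism $QN\to T^*N$.
\end{lem}

\begin{proof}
We first show that every unit vector $v\in T_XN$ equals $v_q$ for some
$q\in Q_XN$. Take $X_k\in N$ approaching $X$ in the direction $v$. Then
$X_k$ is given by a Beltrami coefficient $t_k|q_k|/q_k$, where
$q_k\in Q_XN$ has norm one and $t_k\to0^+$. In a chart centered at $X$ we
have $X_k=t_kv_{q_k}+O(t_k^2)$. Along a subsequence $q_k\to q\in Q_XN$,
and $v_{q_k}\to v_q$ by dominated convergence. So $v=v_q$.

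Let $\xi\in T_X^*N$ be nonzero, and extend it to $\phi\in Q(X)$ of the same
norm. There is $q\in Q_XN$ with $v_q(\phi)=\|\xi\|=\|\phi\|$. Then $\phi$
is a multiple of $q$, so $\phi\in Q_XN$. This proves surjectivity.

Restriction preserves norms on $Q_XN$, since $v_q\in T_XN$ for nonzero
$q\in Q_XN$. If $q,q'\in Q_XN$ have the same nonzero restriction, then
$v_q(q')=\|q\|=\|q'\|$, so $q=q'$. Thus the map is a continuous bijection.
It is proper because it preserves norms.
\end{proof}

\subsection{A generic fiber}
For a quadratic differential $q$ on $X$, let $\hat X$ be the holonomy
double cover and let $\omega$ be the square root of $q$ on $\hat X$. Let
$\Sigma\subset\hat X$ be the preimage of the zeros and marked points. The
class of $\omega$ in the odd cohomology $H^1_-(\hat X,\Sigma;\bC)$ gives
period coordinates on the stratum of $q$. We use the following two results.

\begin{thm}[Wright \cite{Wr}]\label{T:Wright}
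The image in $\cM_{g,n}$ of a totally geodesic submanifold of dimension at
least two is a closed algebraic subvariety.
\end{thm}

\begin{thm}[Eskin--Mirzakhani--Mohammadi \cite{EMM}, Filip \cite{Fi}]
\label{T:EMM}
A closed $\GL$-invariant subset of a stratum is an algebraic subvariety. In
period coordinates it is locally a finite union of complex linear subspaces
defined over $\bR$.
\end{thm}

As in \cite{Wr}, Theorem \ref{T:EMM} applies to quadratic differentials by
passing to holonomy double covers.

\begin{lem}\label{L:Generic}
There is a point $(X,q_0)\in QN$ with the following properties.
\begin{enumerate}
\item Near $(X,q_0)$, the set $QN$ lies in one stratum. In period
coordinates it is an open subset of a $2d$-dimensional subspace $W$ defined
over $\bR$.
\item $E:=Q_XN$ is a $d$-dimensional linear subspace, and
$Q(X)=E\oplus\Ann(T_XN)$.
\end{enumerate}
\end{lem}

\begin{proof}
By Theorem \ref{T:Wright}, the union of the mapping class group translates
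of $N$ is a closed analytic set. By the Baire category theorem the
translates are its irreducible components, so they form a locally finite
family. Hence the image of $QN$ in the bundle of quadratic differentials
over $\cM_{g,n}$ is closed. It is constructible by Theorem \ref{T:EMM}, and
therefore algebraic.

Let $N^\circ$ be the dense open set of points of $N$ lying on no other
translate. Over $N^\circ$ the set $QN$ is analytic, and it has pure
dimension $2d$ by Lemma \ref{L:Restriction}. Near a general point it is
smooth and lies in one stratum. At such a point Theorem \ref{T:EMM} gives
(1).

The fiber $E$ is an analytic cone. The inverse of the restriction map
$E\to T_X^*N$ is continuous and has analytic graph, so it is holomorphic.
It is also homogeneous of degree one, so it is linear. This gives (2).
\end{proof}

We fix $X$, $q_0$, $E$ and $W$ for the rest of the argument. Only the
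differential $q\in E$ will vary.

\section{The local system of a totally geodesic submanifold}

In this section we define a map $\pi:X\to Z$ and a local system $\bV$ on an
open subset of $Z$. The main results are Propositions \ref{P:AllForms} and
\ref{P:Real}.

\subsection{The canonical map}\label{SS:Canonical}
The linear system $E$ defines a nonconstant map $X\to\bP(E^*)$. Let $Z$ be
the normalization of its image, $h$ the genus of $Z$, and $m$ the degree of
the induced map $\pi:X\to Z$. The elements $q\in E$ correspond to sections
$s_q$ of a line bundle on $Z$. These sections have no common zero, and
\[
\dv(q)=\pi^*\dv(s_q)+D
\]
for a fixed divisor $D$. Let $\ell$ be the degree of this line bundle. The
image of $Z$ spans $\bP^{d-1}$, so
\begin{equation}\label{E:Degree}
\ell\ge d-1.
\end{equation}

Let $B\subset Z$ be the image of the ramification points, the marked points
and the support of $D$. Let $E^\circ\subset E$ be the set of $q$ for which
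$s_q$ has $\ell$ simple zeros, none of them in $B$. We call these the
\emph{moving zeros}. By Bertini's theorem $E^\circ$ is a nonempty Zariski
open set, so it is connected and dense. After a small perturbation we may
assume $q_0\in E^\circ$.

Let $q\in E^\circ$. Its double cover $\hat X$ is connected, since $q$ has
simple zeros. For $q'\in E$, the ratio $q'/q$ is a meromorphic function on
$Z$ whose poles are simple and lie at moving zeros. It follows that
$q'/\omega=(q'/q)\,\omega$ is a holomorphic one-form on $\hat X$. Set
\[
A_q=\{q'/\omega: q'\in E\}\subset H^{1,0}_-(\hat X).
\]
Let $p$ be the map from relative to absolute cohomology.

\begin{lem}\label{L:Tangent}
For $q\in E^\circ$ near $q_0$ we have $p(W)=A_q\oplus\overline{A_q}$. In
particular, $p$ is injective on $W$.
\end{lem}

\begin{proof}
The derivative of the absolute class of $\omega$ in the direction $q'\in E$
is the class of $q'/(2\omega)$. So $p(W)$ contains $A_q$, and since it is
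defined over $\bR$ it contains $\overline{A_q}$. The sum of these two
spaces has dimension $2d=\dim W$.
\end{proof}

Let $S\subset Z$ be the union of $B$ and the moving zeros of $q$. Let $\bU$
be the local system on $Z\setminus S$ whose fiber at $z$ is the space of
odd complex functions on the preimage of $z$ in $\hat X$. It has rank $m$,
and its monodromy consists of signed permutation matrices. It therefore has
a flat Hermitian inner product and a flat complex conjugation. The
monodromy around a moving zero is $-1$.

An odd one-form $\eta$ on $\hat X$ can be viewed as a $\bU$-valued one-form
on $Z\setminus S$. Over a small disk we write it as
$(\eta_1,\dots,\eta_m)$, with one entry for each sheet of $\pi$. In this
way the odd holomorphic forms on $\hat X$ are identified with the square
integrable holomorphic $\bU$-valued forms.

\begin{defn}
Over a small disk in $Z\setminus S$, write $\omega=f(z)\,dz$ with $f$
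taking values in $\bC^m$. By analytic continuation, the spans of the values
of $f$ fit together into a local system $\bV\subset\bU$. We denote its rank
by $\rho$.
\end{defn}

Let $H^{1,0}(\bV)$ be the space of odd holomorphic forms on $\hat X$ that
take values in $\bV$. It contains $A_q$.

\subsection{Forms with values in $\bV$}
We now show that it contains nothing else.

\begin{prop}\label{P:AllForms}
For every $q\in E^\circ$ we have $H^{1,0}(\bV)=A_q$.
\end{prop}

The proposition is a consequence of the following pointwise orthogonality
statement.

\begin{lem}\label{L:Orthogonal}
If $\phi\in\Ann(T_XN)$, then $\phi/\omega$ takes values in the orthogonal
complement of $\bV$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{P:AllForms} assuming Lemma
\ref{L:Orthogonal}]
Let $\eta\in H^{1,0}(\bV)$. The product $\eta\omega$ descends to an
integrable quadratic differential on $X$. It has no pole at a zero of $q$
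of odd order, since $\omega$ vanishes to order at least two above such a
point. So $\eta\omega\in Q(X)$. By Lemma \ref{L:Generic} we can write
$\eta\omega=q'+\phi$ with $q'\in E$ and $\phi\in\Ann(T_XN)$. The form
$\phi/\omega=\eta-q'/\omega$ takes values both in $\bV$ and in its
orthogonal complement. Hence $\eta=q'/\omega$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:Orthogonal}]
Put $k(w)=|w|/w$. We start with a fact from Fourier analysis.

\begin{sublem}\label{SL:Fourier}
Let $\sigma$ be a finite complex measure on $\bC$ without atoms. If
$\int k(w-t)\,d\sigma(w)=0$ for all $t\in\bC$, then $\sigma=0$.
\end{sublem}

\begin{proof}
Since $k$ is odd, the hypothesis says that $k*\sigma=0$. The behavior of
$k$ under dilations and rotations shows that, away from the origin, its
Fourier transform is $c\,k(\xi)|\xi|^{-2}$ for a constant $c$. We have
$c\neq0$ because $k$ is not a polynomial.

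Given $\psi\in C_c^\infty(\bC\setminus\{0\})$, let $b$ be the Schwartz
function with $\hat b=\psi/\hat k$. Then $b*k$ has Fourier transform
$\psi$, and Fubini's theorem gives $(b*k)*\sigma=b*(k*\sigma)=0$. So
$\psi\hat\sigma=0$. The continuous function $\hat\sigma$ thus vanishes away
from the origin, and hence everywhere.
\end{proof}

Consider the finite complex measure $\nu=\phi\,|q|/q$ on $X$, which has no
atoms. Let $F=\{q'/q:q'\in E\}$. This is a vector space of meromorphic
functions containing the constants. For nonzero $u\in F$ we have
$v_{uq}\in T_XN$, so
\[
\int_X k(u)\,d\nu=v_{uq}(\phi)=0 .
\]
If $u\in F$ is nonconstant, we apply this to all the functions $u-t$.
Sublemma \ref{SL:Fourier} gives $u_*\nu=0$. In particular
$\int e^{i\operatorname{Re}u}\,d\nu=0$.

Choose a basis $1,u_1,\dots,u_{d-1}$ of $F$. We have shown that the
pushforward of $\nu$ under $(u_1,\dots,u_{d-1})$ has zero Fourier
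transform, so it vanishes. Away from a finite set, this map is $\pi$
followed by an injection. Therefore $\pi_*\nu=0$.

Over a small disk in $Z\setminus S$, write $\omega=f(z)\,dz$ and
$\phi/\omega=a(z)\,dz$. Since $\nu=(\phi/\omega)\,\overline\omega$, the
density of $\pi_*\nu$ is $\sum_i a_i(z)\overline{f_i(z)}$. The function
\[
\sum_{i=1}^m a_i(z)\overline{f_i(z')}
\]
is holomorphic in $z$, is antiholomorphic in $z'$, and vanishes when
$z=z'$. So it vanishes identically. Thus $a(z)$ is orthogonal to every
value of $f$, and these values span $\bV$.
\end{proof}

\begin{cor}\label{C:Irreducible}
The local system $\bV$ is irreducible.
\end{cor}

\begin{proof}
Let $\bV'\subset\bV$ be a nonzero local subsystem. The orthogonal
projection of $\omega$ to $\bV'$ is holomorphic and square integrable. It
is nonzero because the values of $\omega$ span $\bV$. By Proposition
\ref{P:AllForms} it equals $u\omega$ for a nonzero meromorphic function $u$
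on $Z$. So $\omega$ takes values in $\bV'$, and $\bV'=\bV$.
\end{proof}

\subsection{The real structure}
Let $j:Z\setminus S\to Z$ be the inclusion. Then
$H^1_-(\hat X;\bC)=H^1(Z,j_*\bU)$, and $H^1(\bV):=H^1(Z,j_*\bV)$ is a
direct summand. Orthogonal projection to $\bV$ preserves square integrable
holomorphic and antiholomorphic forms. So $H^1(\bV)$ consists of the
classes whose harmonic representatives take values in $\bV$.

If $q$ is replaced by a nearby $q'\in E^\circ$, then over a small disk
$\omega$ is multiplied by the scalar function $\sqrt{q'/q}$. All values of
$f$ are rescaled, and their span does not change. Hence $H^1(\bV)$ is a
flat subbundle of $H^1_-(\hat X;\bC)$ over $E^\circ$.

\begin{prop}\label{P:Real}
If $d\ge3$, then $\overline\bV=\bV$.
\end{prop}

\begin{proof}
Suppose not. Then $\bV\cap\overline\bV=0$ by Corollary
\ref{C:Irreducible}. The forms in $\overline{A_q}$ take values in
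$\overline\bV$, so Lemma \ref{L:Tangent} gives
\[
A_q=p(W)\cap H^1(\bV)
\]
for $q$ near $q_0$. Thus the holomorphic subbundle $A_q$ is flat near
$q_0$. By analytic continuation it is flat on all of $E^\circ$. We will
contradict this by letting two moving zeros collide.

Since $d\ge3$, the image of $Z$ in $\bP^{d-1}$ is not a line. By biduality,
its dual variety is an irreducible hypersurface that is not a hyperplane,
and a general tangent hyperplane has exactly one tangency, which is
ordinary. Such a hyperplane avoids any given finite set. So there is
$q_1\in E$ such that $s_{q_1}$ has one double zero $z_1$, its other zeros
are simple, and none of its zeros lie in $B$.

Choose $q'\in E$ with $s_{q'}(z_1)\ne0$, and let $q=q_1+tq'$ for small
$t\ne0$. Then $q\in E^\circ$, and two moving zeros lie near $z_1$. The
preimage in $\hat X$ of a short arc joining them consists of disjoint
simple closed curves $\delta_1,\dots,\delta_m$. On each sheet $q$ is a unit
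times $(z-z_+)(z-z_-)\,dz^2$, where $z_\pm$ are the two zeros. So
$\int_{\delta_i}\omega$ is asymptotic to a nonzero constant times
$(z_+-z_-)^2$, and in particular it is nonzero.

As $t$ goes once around $0$, the monodromy is the product of the Dehn
twists in the $\delta_i$. It preserves $A_q$, which contains the class of
$\omega$. By the Picard--Lefschetz formula,
\[
\xi=\sum_{i=1}^m\Big(\int_{\delta_i}\omega\Big)\delta_i^*\in A_q,
\]
where $\delta_i^*$ is the Poincar\'e dual of $\delta_i$. The $\delta_i$ are
disjoint, so $\xi\cup\overline\xi=0$. Since $\xi$ is the class of a
holomorphic form, this forces $\xi=0$. On the other hand
\[
\xi\cup[\overline\omega]=\pm\sum_{i=1}^m
\Big|\int_{\delta_i}\omega\Big|^2\neq0,
\]
which is a contradiction.
\end{proof}

\section{Gauss--Bonnet and local monodromy}\label{S:GB}

The goal of this section is the following.

\begin{prop}\label{P:RankOne}
If $d\ge3$, then $\rho=1$, and every element of $E$ is the pullback of a
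quadratic differential on $Z$.
\end{prop}

Assume $d\ge3$ and fix $q\in E^\circ$. For $z\in S$, let $c_z$ be the
codimension in $\bV$ of the fixed space of the local monodromy at $z$. We
compute $\sum_{z\in B}c_z$ from cohomology, and then estimate it using the
orders of the singularities.

\begin{lem}\label{L:Euler}
We have $2d=\rho\,(2h-2+\ell)+\sum_{z\in B}c_z$.
\end{lem}

\begin{proof}
By Proposition \ref{P:Real},
$H^1(\bV)=H^{1,0}(\bV)\oplus\overline{H^{1,0}(\bV)}$. This has dimension
$2d$ by Proposition \ref{P:AllForms}. The Euler characteristic of $j_*\bV$
is $\rho(2-2h)-\sum_{z\in S}c_z$. At each of the $\ell$ moving zeros the
monodromy is $-1$, so $c_z=\rho$ there. For the same reason $j_*\bV$ has no
cohomology in degrees $0$ and $2$.
\end{proof}

\begin{lem}\label{L:GB}
If $\rho\ge2$, then $\sum_{z\in B}c_z>\ell+4-4h$.
\end{lem}

\begin{proof}
Let $w$ be a local coordinate centered at $z\in S$. In a flat multivalued
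frame, $\omega$ has a Puiseux expansion
\[
\omega=\big(a_z\,w^{\theta_z-1}+\text{higher order terms}\big)\,dw,
\qquad 0\ne a_z\in\bV .
\]
Thus $2\pi\theta_z$ is the cone angle at $z$ of the metric
$\sum_i|\omega_i|^2$. We have $\theta_z>0$ by square integrability, and
$\theta_z=3/2$ at a moving zero. Since $\omega$ is single valued as a
$\bV$-valued form, $a_z$ is an eigenvector of the local monodromy. For a
suitable orientation of the loop, the eigenvalue is $e^{2\pi i\theta_z}$.

\begin{sublem}\label{SL:Local}
For every $z\in S$ we have $c_z\ge2(1-\theta_z)$.
\end{sublem}

\begin{proof}
There is nothing to prove if $\theta_z\ge1$. If $1/2\le\theta_z<1$, the
eigenvalue is not $1$, so $c_z\ge1$. If $0<\theta_z<1/2$, the eigenvalue is
not real. Its conjugate is then also an eigenvalue by Proposition
\ref{P:Real}, so $c_z\ge2$.
\end{proof}

The next statement is Gauss--Bonnet for the metric $\sum_i|\omega_i|^2$,
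which is nonpositively curved and is flat only if $\rho=1$. We give an
algebraic proof.

\begin{sublem}\label{SL:Global}
If $\rho\ge2$, then $\sum_{z\in S}(\theta_z-1)<2h-2$.
\end{sublem}

\begin{proof}
Let $Y\to Z$ be the finite Galois cover defined by the monodromy of $\bU$.
Let $G$ be its group and $e_z$ its ramification index over $z\in S$. The
entries $\omega_i$ become holomorphic one-forms on $Y$, and they span a
space of dimension $\rho$. Their divisor of common zeros has multiplicity
$e_z\theta_z-1$ at each point over $z\in S$. Two of the forms are not
proportional, so this divisor has degree strictly less than that of the
canonical class of $Y$. By Riemann--Hurwitz,
\[
|G|\sum_{z\in S}\Big(\theta_z-\frac1{e_z}\Big)
<|G|\Big(2h-2+\sum_{z\in S}\Big(1-\frac1{e_z}\Big)\Big).
\]
This is the desired inequality.
\end{proof}

The moving zeros contribute $\ell/2$ to the sum in Sublemma
\ref{SL:Global}. Hence $\sum_{z\in B}(1-\theta_z)>\ell/2+2-2h$, and
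Sublemma \ref{SL:Local} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:RankOne}]
Suppose $\rho\ge2$. By \eqref{E:Degree} we have $\ell\ge2$, so
$2h-2+\ell\ge0$. Lemmas \ref{L:Euler} and \ref{L:GB} now give
\[
2d>2(2h-2+\ell)+(\ell+4-4h)=3\ell\ge3(d-1).
\]
So $d<3$, contrary to our assumption.

Therefore $\rho=1$. By Proposition \ref{P:Real} the monodromy of $\bV$ is
$\pm1$. So $\omega_1^2$ continues to a single valued quadratic differential
$q_Z$ on $Z\setminus S$. Since $X$ is connected, every $\omega_i^2$ is an
analytic continuation of $\omega_1^2$. Hence $q=\pi^*q_Z$. The differential
$q_Z$ is integrable, so it is meromorphic on $Z$ with at most simple poles.
Every other element of $E$ is $q$ times a function on $Z$.
\end{proof}

\section{Proof of Theorem \ref{T:main}}

We prove the following more precise statement.

\begin{thm}\label{T:main2}
Suppose $d\ge3$, and let $\pi:X\to Z$ be the map of Section
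\ref{SS:Canonical}. There is a finite set $P\subset Z$ such that
\begin{enumerate}
\item $Q_XN=\pi^*Q(Z,P)$,
\item $\pi$ is admissible, and
\item $N$ is the image of $\cT(Z,P)$.
\end{enumerate}
\end{thm}

By Proposition \ref{P:RankOne} we can write $E=\pi^*E_Z$, where $E_Z$ is a
space of quadratic differentials on $Z$. We write $q=\pi^*q_Z$. For
$q\in E^\circ$, let $\hat Z$ be the holonomy double cover of $(Z,q_Z)$ and
let $\omega_Z$ be the square root of $q_Z$ on it. The map $\pi$ lifts to a
map $\hat X\to\hat Z$ that pulls $\omega_Z$ back to $\omega$.

\subsection{The differentials on the base}
For $z\in B$, let $k_z\ge-1$ be the least order at $z$ of an element of
$E_Z$. This is the order of $q_Z$ for every $q\in E^\circ$. Set
$P=\{z\in B:k_z=-1\}$.

\begin{lem}\label{L:Complete}
We have $E_Z=Q(Z,P)$, and $K_Z^2(P)$ is very ample.
\end{lem}

\begin{proof}
Fix $q\in E^\circ$. Since $\rho=1$, the elements of $H^{1,0}(\bV)$ are the
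pullbacks of the odd holomorphic forms on $\hat Z$. These are the forms
$\phi/\omega_Z$, where $\phi$ is a section of
\[
\cL=K_Z^2\Big(-\sum_{z\in B}\lfloor k_z/2\rfloor\, z\Big).
\]
So Proposition \ref{P:AllForms} gives $E_Z=H^0(\cL)$.

Let $o$ be the number of $z\in B$ with $k_z$ odd. Since
$\ell+\sum k_z=4h-4$, the number $\ell+o$ is even and
\[
\deg\cL=2h-2+(\ell+o)/2.
\]
Suppose $\ell+o=2$. Then $\ell=2$ by \eqref{E:Degree}, so $Z$ is a conic
and $h=0$. This gives $\deg\cL<0$, which is impossible. Hence
$\deg\cL\ge2h$, and $\cL$ has no base points. It follows that
$k_z=\lfloor k_z/2\rfloor$ for every $z\in B$, that is, $k_z\in\{-1,0\}$.
Thus $\cL=K_Z^2(P)$.

We now have $d=3h-3+|P|\ge3$. This implies $\deg\cL\ge2h+1$ unless $h=2$
and $P$ is empty. In that case $\cL$ would define a map of degree two onto
a conic, whereas by construction $Z$ maps birationally to its image. So
$\cL$ is very ample.
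\end{proof}

\subsection{Branch points and marked points}
It remains to rule out branching or marking away from $P$.

\begin{lem}\label{L:NoExtra}
If $x\in X$ is a ramification point or a marked point, then $\pi(x)\in P$.
\end{lem}

\begin{proof}
Suppose $z=\pi(x)\notin P$. Then $x$ is a zero or a marked point of $q_0$,
and it has even order. So it has two preimages in $\hat X$, both in
$\Sigma$. Consider the period along a path joining them. By Lemma
\ref{L:Tangent}, the map $p$ is injective on $W$, so on $W$ this period is
a linear combination of absolute periods. Pushing forward to $\hat Z$, we
obtain an identity
\begin{equation}\label{E:Relation}
\int_\gamma\omega_Z=\int_\beta\omega_Z
\end{equation}
for all $q\in E^\circ$ near $q_0$. Here $\gamma$ is a path joining the two
preimages of $z$, and $\beta\in H_1(\hat Z;\bC)$. By analytic continuation,
an identity of this form holds near every point of $E^\circ$.

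Since $K_Z^2(P)$ is very ample, there is $q_2\in E$ such that $s_{q_2}$ has
simple zeros, one at $z$ and the others outside $B$. The surfaces $\hat Z$
form a smooth family over a neighborhood of $q_2$ in $E$. So the absolute
periods of $\omega_Z$ are holomorphic on this whole neighborhood.

Consider \eqref{E:Relation} at a point of $E^\circ$ close to $q_2$. After
changing $\beta$, we may assume that $\gamma$ is the lift of a short arc
joining $z$ to the nearby moving zero. Let $t$ be the value of $q_Z$ at $z$
in a fixed local coordinate. This is a nonzero linear function on $E$ that
vanishes at $q_2$. The left side of \eqref{E:Relation} is $t^{3/2}$ times a
nonvanishing holomorphic function. It does not extend holomorphically
across $t=0$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main2}]
Part (1) is Lemma \ref{L:Complete}. Lemma \ref{L:NoExtra} gives the first
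condition in the definition of admissible. At an unramified point of
$\pi^{-1}(P)$ the differential $q_0\in Q(X)$ has a pole, so that point is
marked. This proves (2).

Since $N$ is totally geodesic, it is the union of the disks generated by
the nonzero elements of $Q_XN$. By (1) and Lemma \ref{L:Cover}, this union
is the image of $\cT(Z,P)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Isometry}]
The Kobayashi distance of a hyperbolic manifold is locally bi-Lipschitz to
a Euclidean distance. So the map is an injective immersion. It is proper
because $M$ is complete. Its image $N$ is therefore a closed complex
submanifold biholomorphic to $M$.

A complete locally compact length space is geodesic, and Teichm\"uller
space is uniquely geodesic. So $N$ contains the geodesic segment between
any two of its points. By the identity theorem it contains the whole disk
through them. Now apply Theorem \ref{T:main} and Lemma \ref{L:Cover}.
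\end{proof}

\subsection{An open problem}\label{SS:Open}
Proposition \ref{P:AllForms} and Corollary \ref{C:Irreducible} also hold
when $d=2$. In that case $Z$ is a sphere and there is a single moving zero.
The coefficient $2h-2+\ell$ of $\rho$ in Lemma \ref{L:Euler} is then
negative, and the count in Section \ref{S:GB} no longer bounds $\rho$.

\begin{ex}
For the surface in $\cT_{1,3}$ constructed in \cite{MMW}, the map $\pi$ has
degree three and six simple branch points. The local system $\bV$ has rank
two, and its monodromy at each branch point is a reflection. The formula of
Lemma \ref{L:Euler} reads $4=-2+6$.
\end{ex}

\begin{prob}
Which local systems $\bV$ on the punctured sphere arise from totally
geodesic surfaces? In particular, can $\bV$ have rank greater than two?
\end{prob}

\end{document}
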